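\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}^{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title{Rational maps with infinitely many rational multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37P05, 37P35; Secondary 37F10, 37P30}

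\begin{abstract}
We prove that a rational map that is not postcritically finite has only finitely many cycles whose multiplier is rational or, more generally, has bounded degree over a given finitely generated field. For these maps, this replaces ``not all'' with ``only finitely many'' in Milnor's conjecture and in its known generalizations. We also show that, once finitely many cycles are discarded, the multipliers of any $N$ cycles generate a group of rank at least $N/s$, where $s$ is the number of infinite critical orbits. In the unicritical case, they are thus multiplicatively independent.
\end{abstract}

\maketitle

\section{Introduction}

Let $f \colon \PP(\C) \rightarrow \PP(\C)$ be a rational map of degree $d \geq 2$. A \emph{cycle} of $f$ with \emph{period} $n$ is a set $\cC$ of $n$ points that $f$ permutes cyclically. The derivative of $f^{\circ n}$ takes the same value $\lambda(\cC)$ at all the points of $\cC$, and this value is the \emph{multiplier} of the cycle.

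The map $f$ is \emph{exceptional} if it is a power map, a Chebyshev map or a Latt\`{e}s map. The multipliers of such a map all lie in one imaginary quadratic field~\cite{M2006}, whereas no number field contains all the multipliers of a nonexceptional map~\cite{H2023}. Our aim is to determine how many of them a number field can contain.

\begin{definition}
Two points lie in the same \emph{grand orbit} of $f$ if their forward orbits meet. We denote by $s(f)$ the number of grand orbits that contain a critical point with infinite forward orbit. The map $f$ is \emph{postcritically finite} if $s(f) = 0$.
\end{definition}

We always have $s(f) \leq 2 d -2$, and $s(f) \leq 1$ if $f$ is a unicritical polynomial. Exceptional maps are postcritically finite. Apart from the flexible Latt\`{e}s maps, the postcritically finite maps form countably many conjugacy classes, and only finitely many of those of degree $d$ are defined over a given number field~\cite{BIJL2014}.

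\subsection{Statement of the results}

Our main result says in particular that a rational map with infinitely many rational multipliers is postcritically finite.

\begin{theorem}
\label{theorem:finite}
Let $f \in \C(z)$ be a rational map of degree $d \geq 2$ that is not postcritically finite, let $K$ be a finitely generated subfield of $\C$ and let $D \geq 1$. Then only finitely many cycles of $f$ have a multiplier of degree at most $D$ over $K$.

More generally, there are only finitely many cycles $\cC$ such that $\lambda(\cC)^{m}$ or $\lvert \lambda(\cC) \rvert^{m}$ has degree at most $D$ over $K$ for some integer $m \geq 1$, which may depend on $\cC$.
\end{theorem}

We also control the multiplicative relations between the multipliers.

\begin{theorem}
\label{theorem:rank}
Let $f \in \C(z)$ be a rational map of degree $d \geq 2$ that is not postcritically finite, and set $s = s(f)$. There is a finite set $\mathcal{E}$ of cycles with the following property. For every $N \geq 1$, the multipliers of any $N$ distinct cycles outside $\mathcal{E}$ generate a subgroup of $\C^{*}$ of rank at least $N/s$, and their moduli generate a subgroup of rank at least $N/(2 s)$.
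\end{theorem}

Thus, outside $\mathcal{E}$, at most $s$ cycles share a multiplier and at most $2 s$ cycles share a characteristic exponent $\frac{1}{n} \log \lvert \lambda \rvert$. The case $s = 1$ gives the following:

\begin{corollary}
If $f$ is a unicritical polynomial map that is not postcritically finite, then the multipliers of all but finitely many of its cycles form a multiplicatively independent family.
\end{corollary}

\begin{example}
Let $f(z) = z^{s +1} +a z$, with $a$ transcendental. Then $1 \leq s(f) \leq s$, and $f$ commutes with the rotations of order dividing $s$. The cycles with large prime period therefore come in groups of $s$ with a common multiplier. Hence the bound $N/s$ is optimal for every $s \geq 1$.
\end{example}

Both theorems rest on the fact that almost every cycle is $p$-adically attracting for some large prime $p$.

\begin{theorem}
\label{theorem:attracting}
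Let $K$ be a number field, let $S$ be a finite set of places of $K$ and let $f \in K(z)$ be a rational map of degree $d \geq 2$ that is not postcritically finite. Then, for all but finitely many cycles $\cC$ of $f$, there is a place $w$ of $\Qb$ that does not lie above $S$ and satisfies $\lvert \lambda(\cC) \rvert_{w} < 1$.
\end{theorem}

Finally, for parabolic unicritical polynomials, only the parabolic cycle needs to be discarded.

\begin{proposition}
\label{proposition:parabolic}
Let $f \colon \C \rightarrow \C$ be a unicritical polynomial map that has a cycle whose multiplier is a root of unity. Then the multipliers of its other cycles in $\C$ are multiplicatively independent.
\end{proposition}

Huguin asked in~\cite[Section~3.3]{H2020} whether a unicritical polynomial can have both a cycle with period $n$ and multiplier $1$ and two distinct cycles with period $n$ and equal multipliers. Proposition~\ref{proposition:parabolic} shows that it cannot.

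\subsection{Motivation}

Milnor~\cite{M2006} conjectured that a rational map whose multipliers are all integers is exceptional. Huguin~\cite{H2020} proved this for unicritical polynomials with rational multipliers and raised the question for arbitrary number fields. Ji and Xie~\cite{JX2023} proved the conjecture, and Huguin~\cite{H2023} then settled the case of number fields. Ji, Xie and Zhang~\cite{JXZ} extended this to powers of the moduli of the multipliers. They also showed that the nonzero multipliers of a nonexceptional map generate a group of infinite rank, which answers a question of Levy and Tucker. The most general statement so far is due to Zhang~\cite[Theorem~A]{Z2026}: if, for all but finitely many cycles, some power of $\lvert \lambda(\cC) \rvert$ has bounded degree over a finitely generated field, then $f$ is exceptional.

Each of these results produces infinitely many cycles that violate the arithmetic condition under study. The equidistribution arguments of~\cite{H2023,JXZ,Z2026} use atypical cycles, whose characteristic exponents stay above the Lyapunov exponent of the measure of maximal entropy. Theorem~\ref{theorem:finite} shows that all but finitely many cycles violate the condition. It is the analog for multipliers of Northcott's theorem on periodic points of bounded degree. It does not follow from a bound on heights, as the heights of the multipliers are unbounded.

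The idea of using the primes modulo which a wandering critical point becomes periodic appears in~\cite{JXZ}, where it yields infinitely many independent multipliers. Theorem~\ref{theorem:attracting} goes in the opposite direction: it starts from an arbitrary cycle and finds such a prime. It is close to Ih's conjecture on $S$-integral preperiodic points (see~\cite{BIR2008,P2008}).

Our method says nothing about nonexceptional postcritically finite maps, for which the conclusion of Theorem~\ref{theorem:finite} remains open (see Question~\ref{question:pcf}).

\subsection{Organization of the paper}

In Section~\ref{section:proofs}, we derive our results from three propositions on maps defined over number fields.

In Section~\ref{section:places}, we prove the first two. The main point is that a cycle whose multiplier is an $S$-unit has a bounded number of Galois conjugates.

In Appendix~\ref{section:conjugates}, we prove the third one, which states that only finitely many cycles have a bounded number of conjugates.

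\section{Proofs of the results}
\label{section:proofs}

From now on, all rational maps have degree $d \geq 2$. Let $K$ be a number field and let $S$ be a set of places of $K$. A \emph{place outside $S$} is a place of $\Qb$ that does not lie above $S$. An \emph{$S$-unit} is an algebraic number with absolute value $1$ at all such places. If $f \in K(z)$, then $\Gal(\Qb/K)$ permutes the cycles of $f$, and $\lambda(\sigma \cC) = \sigma(\lambda(\cC))$. The cycles $\sigma \cC$ are the \emph{conjugates} of $\cC$ over $K$. Note that a cycle with a single conjugate may consist of points of large degree.

We shall use the three results below. The first one is standard.

\begin{proposition}
\label{proposition:good}
Let $f \in K(z)$. There is a finite set $S_{f}$ of places of $K$, containing the archimedean ones, such that, for every place $w$ outside $S_{f}$,
\begin{itemize}
\item every cycle $\cC$ of $f$ satisfies $\lvert \lambda(\cC) \rvert_{w} \leq 1$;
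\item at most $s(f)$ cycles $\cC$ of $f$ satisfy $0 < \lvert \lambda(\cC) \rvert_{w} < 1$.
\end{itemize}
\end{proposition}

\begin{proposition}
\label{proposition:units}
Assume that $f \in K(z)$ is not postcritically finite and $S$ is a finite set of places of $K$. Then there exists $r_{0} \geq 1$ such that every cycle of $f$ whose multiplier is an $S$-unit has at most $r_{0}$ conjugates over $K$.
\end{proposition}

\begin{proposition}
\label{proposition:conjugates}
Assume that $f \in K(z)$ is not postcritically finite and $D \geq 1$. Then only finitely many cycles of $f$ have at most $D$ conjugates over $K$.
\end{proposition}

\subsection{Maps defined over a number field}

\begin{proof}[Proof of Theorem~\ref{theorem:attracting}]
We may assume that $S$ contains $S_{f}$. If $\lvert \lambda(\cC) \rvert_{w} \geq 1$ for every place $w$ outside $S$, then $\lambda(\cC)$ is an $S$-unit by Proposition~\ref{proposition:good}. By Proposition~\ref{proposition:units}, the cycle $\cC$ has at most $r_{0}$ conjugates. By Proposition~\ref{proposition:conjugates}, there are finitely many such cycles.
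\end{proof}

\subsection{Complex rational maps}

We pass from $\C$ to $\Qb$ by specializing $f$ together with its complex conjugate.

\begin{lemma}
\label{lemma:special}
Assume that $f \in \C(z)$ is not postcritically finite and $K \subset \C$ is a finitely generated field. Then there exist a valuation ring $\cO$ of $\C$, a homomorphism $\pi \colon \cO \rightarrow \Qb$ whose kernel is the maximal ideal, a number field $K_{0}$ and maps $g_{1}, g_{2} \in K_{0}(z)$ with $1 \leq s(g_{i}) \leq s(f)$ such that the following hold.
\begin{enumerate}
\item If $\lambda$ is a multiplier of $f$ and $a, b \geq 0$ are integers, then $\beta = \lambda^{a} \overline{\lambda}{}^{b}$ lies in $\cO$. If $\beta$ has degree at most $D$ over $K$, then $\pi(\beta)$ has degree at most $D$ over $K_{0}$.
\item For $i \in \lbrace 1, 2 \rbrace$, there is an injection $\cC \mapsto \cC_{i}$ from a cofinite set of cycles of $f$ to the set of cycles of $g_{i}$, and we have
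\[ \lambda(\cC_{1}) = \pi\bigl( \lambda(\cC) \bigr) \quad \text{and} \quad \lambda(\cC_{2}) = \pi\bigl( \overline{\lambda(\cC)} \bigr) \, \text{.} \]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_{1} = f$, and let $f_{2}$ be obtained by conjugating the coefficients of $f$. Choose a critical point $c_{i}$ of $f_{i}$ with infinite orbit. Let $A \subset \C$ be an integrally closed finitely generated $\Q$-algebra whose field of fractions contains $K$. We take $A$ so large that $c_{1}, c_{2} \in A \cup \lbrace \infty \rbrace$ and that $f_{1}$ and $f_{2}$ have homogeneous lifts with coefficients in $A$ and resultants in $A^{\times}$.

By Noether normalization, there exists $B \geq 1$ such that every nonempty open subset of $\operatorname{Spec} A$ contains a closed point of degree at most $B$ over $\Q$. By~\cite[Theorem~1.1]{BIJL2014}, the postcritically finite maps of degree $d$ defined over number fields of degree at most $B$ form finitely many conjugacy classes, apart from the flexible Latt\`{e}s maps. Hence there exists $t$ such that each critical orbit of each of these maps, the Latt\`{e}s maps included, has at most $t$ elements. Choose a closed point of degree at most $B$ at which $c_{i}, f_{i}(c_{i}), \dotsc, f_{i}^{\circ t}(c_{i})$ remain pairwise distinct for each $i$. It gives a homomorphism $\pi \colon A \rightarrow K_{0}$ such that the maps $g_{i} = \pi(f_{i})$ are not postcritically finite. By Chevalley's extension theorem, $\pi$ extends to a valuation ring $\cO$ of $\C$ as in the statement.

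The reduction map $\PP(\C) \rightarrow \PP(\Qb)$ semiconjugates $f_{i}$ to $g_{i}$ and sends the critical points of $f_{i}$ onto those of $g_{i}$. Therefore, $s(g_{i}) \leq s(f)$.

The maps $f_{i}$ have good reduction over every valuation ring of $\C$ containing $A$. Their multipliers lie in all these rings, and so they are integral over $A$. Thus, the minimal polynomial of $\beta$ over the field of fractions of $A$ has coefficients in $A$, which proves~(1).

For every $n \geq 1$, the divisor of fixed points of $f_{i}^{\circ n}$ reduces to that of $g_{i}^{\circ n}$. Let $x$ be a periodic point of $g_{i}$ with period $k$. If its multiplier is not a root of unity, then $x$ is a simple fixed point of $g_{i}^{\circ k l}$ for all $l \geq 1$. It is then the reduction of exactly one periodic point of $f_{i}$. This point has period $k$, and its multiplier reduces to that of $x$. Only finitely many periodic points $x$ of $g_{i}$ have a root of unity as multiplier. For each of them, the multiplicity of $x$ as a fixed point of $g_{i}^{\circ k l}$ is bounded independently of $l$, so that $x$ is the reduction of finitely many periodic points. We obtain~(2) by letting $\cC_{1}$ and $\cC_{2}$ be the reductions of $\cC$ and of its complex conjugate.
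\end{proof}

Keep the notation of Lemma~\ref{lemma:special}, taking $K = \Q$ for Theorem~\ref{theorem:rank}, and set $s = s(f)$ and $S = S_{g_{1}} \cup S_{g_{2}}$. By Theorem~\ref{theorem:attracting}, there is a finite set $\mathcal{E}$ of cycles of $f$ such that, for every $\cC \notin \mathcal{E}$, the cycles $\cC_{1}$ and $\cC_{2}$ are defined, their multipliers are nonzero and
\[ \lvert \lambda(\cC_{1}) \rvert_{w(\cC)} < 1 \]
for some place $w(\cC)$ outside $S$.

\begin{proof}[Proof of Theorem~\ref{theorem:rank}]
For $\cC \notin \mathcal{E}$, both $\lambda(\cC)$ and $\lvert \lambda(\cC) \rvert^{2}$ lie in $\cO^{\times}$. Consider the group homomorphism
\[ \ell_{\cC} \colon \cO^{\times} \rightarrow \mathbb{R} \, \text{,} \quad \beta \mapsto \log \lvert \pi(\beta) \rvert_{w(\cC)} \, \text{.} \]
By Proposition~\ref{proposition:good}, the cycles $\cC' \notin \mathcal{E}$ with $\ell_{\cC}(\lambda(\cC')) \neq 0$ include $\cC$ and number at most $s$. Similarly, those with $\ell_{\cC}(\lvert \lambda(\cC') \rvert^{2}) \neq 0$ include $\cC$ and number at most $2 s$.

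Given $N$ cycles outside $\mathcal{E}$, select one of them, say $\cC^{1}$, and remove all the cycles on whose multiplier $\ell_{\cC^{1}}$ does not vanish. Select $\cC^{2}$ among the remaining ones, and continue. We obtain cycles $\cC^{1}, \dotsc, \cC^{k}$, with $k \geq N/s$, such that the matrix $\bigl( \ell_{\cC^{i}}(\lambda(\cC^{j})) \bigr)_{i, j}$ is triangular with nonzero diagonal entries. Their multipliers are therefore multiplicatively independent. The same procedure, applied to the squared moduli, selects at least $N/(2 s)$ cycles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:finite}]
Let $\cC \notin \mathcal{E}$ be a cycle as in the statement, and set $w = w(\cC)$. By Lemma~\ref{lemma:special}, there exist $m \geq 1$ and $m' \in \lbrace 0, m \rbrace$ such that
\[ \gamma = \lambda(\cC_{1})^{m} \lambda(\cC_{2})^{m'} \]
generates an extension $L$ of $K_{0}$ of degree at most $D$. We have $\lvert \gamma \rvert_{w} < 1$. Every $\sigma \in \Gal(\Qb/L)$ fixes $\gamma$, and hence satisfies
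\[ 0 < \lvert \lambda(\sigma \cC_{1}) \rvert_{w} < 1 \quad \text{or} \quad 0 < \lvert \lambda(\sigma \cC_{2}) \rvert_{w} < 1 \, \text{.} \]
Let $r_{i}$ be the number of conjugates of $\cC_{i}$ over $L$. By Proposition~\ref{proposition:good}, these two conditions define subsets of $\Gal(\Qb/L)$ with Haar measures at most $s/r_{1}$ and $s/r_{2}$. It follows that $r_{i} \leq 2 s$ for some $i$, and then $\cC_{i}$ has at most $2 s D$ conjugates over $K_{0}$. By Proposition~\ref{proposition:conjugates}, this leaves finitely many possibilities for $\cC_{i}$, and thus for $\cC$.
\end{proof}

\subsection{Parabolic unicritical polynomial maps}

In this case, an attracting place can be found directly.

\begin{proof}[Proof of Proposition~\ref{proposition:parabolic}]
We may assume that $f(z) = z^{d} +c$. Since $f$ has a parabolic cycle, $c$ is algebraic (see~\cite[Section~3]{H2020}). A cycle $\cC \subset \C$ with period $n$ has multiplier $d^{n} \prod_{z \in \cC} z^{d -1}$. Let $w$ be a finite place of $\Qb$.

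Suppose that $\lvert c \rvert_{w} > 1$. Every point $z$ with $\lvert z \rvert_{w}^{d} \neq \lvert c \rvert_{w}$ escapes to infinity. Hence $\lvert \lambda(\cC) \rvert_{w} = \rho^{n}$, where $\rho = \lvert d \rvert_{w} \lvert c \rvert_{w}^{(d -1)/d}$. The parabolic cycle shows that $\rho = 1$, and so all the multipliers are units at $w$.

Suppose that $\lvert c \rvert_{w} \leq 1$. Then the periodic points are integral at $w$, and the parabolic cycle shows that $\lvert d \rvert_{w} = 1$. Thus, $\lvert \lambda(\cC) \rvert_{w} \leq 1$, with strict inequality only if $\cC$ meets the disk $\lvert z \rvert_{w} < 1$. In that case, the orbit of $0$ converges to $\cC$ by Lemma~\ref{lemma:disk} below. Hence at most one cycle has a multiplier that is not a unit at $w$.

Now let $\cC$ be a cycle other than the parabolic one. We have shown that $\lambda(\cC)$ is an algebraic integer. A unicritical polynomial has at most one nonrepelling cycle in $\C$, and each Galois conjugate of $f$ has a parabolic cycle. Therefore, all the conjugates of $\lambda(\cC)$ have modulus greater than $1$. It follows that $0 < \lvert \lambda(\cC) \rvert_{w} < 1$ for some finite place $w$. As the multipliers of the other cycles are units at $w$, the number $\lambda(\cC)$ occurs in no multiplicative relation.
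\end{proof}

\section{The places at which a cycle is attracting}
\label{section:places}

Fix a number field $K$, a map $f \in K(z)$ and a homogeneous lift $F$ of $f$ defined over $K$. For each place $v$ of $K$, we normalize $\lvert \cdot \rvert_{v}$ to extend the usual or the $p$-adic absolute value of $\Q$, we set $n_{v} = [K_{v} : \Q_{v}]/[K : \Q]$ and we fix an embedding $\Qb \subset \C_{v}$ over $K$. The \emph{chordal distance} between $x, y \in \PP(\C_{v})$, with lifts $\hat{x}, \hat{y} \in \C_{v}^{2}$, is
\[ \delta_{v}(x, y) = \frac{\lvert \det(\hat{x}, \hat{y}) \rvert_{v}}{\lVert \hat{x} \rVert_{v} \lVert \hat{y} \rVert_{v}} \leq 1 \, \text{,} \]
where $\lVert \cdot \rVert_{v}$ is the Euclidean norm if $v$ is archimedean and the maximum norm otherwise.

\subsection{Places of good reduction}

\begin{lemma}
\label{lemma:disk}
Assume that $f$ has good reduction at a finite place $w$ of $\Qb$, and let $x$ be a periodic point with period $n$ and multiplier $\lambda$. Then $\lvert \lambda \rvert_{w} \leq 1$. If $\lvert \lambda \rvert_{w} < 1$, then every point with the same reduction as $x$ converges to $x$ under iteration of $f^{\circ n}$.
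\end{lemma}

\begin{proof}
After a change of coordinate with good reduction, we have $x = 0$. On the open unit disk, $f^{\circ n}$ is then given by a power series $\lambda z +\dotsb$ with integral coefficients. Hence $\lvert f^{\circ n}(z) \rvert_{w} \leq \max\lbrace \lvert \lambda \rvert_{w}, \lvert z \rvert_{w} \rbrace \lvert z \rvert_{w}$ on this disk.
\end{proof}

Let $\Pi$ be the finite set formed by the preperiodic critical points of $f$ and their iterates. We define $S_{f}$ to consist of the archimedean places, the places with residue characteristic at most $d$, those at which $F$ is not integral or $\res F$ is not a unit, and those above which two points of $\Pi$ have the same reduction.

At a place $w$ outside $S_{f}$, the Jacobian determinant of $F$ has nonzero reduction. Thus, the critical points of the reduced map are the reductions of those of $f$. By the chain rule,
\begin{equation}
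\label{equation:critical}
\lvert \lambda(\cC) \rvert_{w} < 1 \iff \text{$\cC$ meets the residue class of a critical point of $f$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{proposition:good}]
The first assertion follows from Lemma~\ref{lemma:disk}. Suppose that $0 < \lvert \lambda(\cC) \rvert_{w} < 1$. By~\eqref{equation:critical}, some $x \in \cC$ has the same reduction as a critical point $c$, and the orbit of $c$ converges to $\cC$. If $c$ were preperiodic, then we would have $x \in \Pi$, whence $x = c$ and $\lambda(\cC) = 0$. Therefore, $c$ has infinite orbit. Since the grand orbit of $c$ determines $\cC$, there are at most $s(f)$ such cycles.
\end{proof}

\subsection{The energy of a set of periodic points}

We recall some potential theory, for which we refer to~\cite[Chapter~10]{BR2010} and~\cite{FRL2006}. The \emph{Arakelov--Green function} of $f$ at $v$ is
\[ G_{v}(x, y) = -\log \delta_{v}(x, y) +u_{v}(x) +u_{v}(y) \, \text{,} \]
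where
\[ u_{v}(x) = \lim_{k \rightarrow \infty} \frac{\log \lVert F^{\circ k}(\hat{x}) \rVert_{v}}{d^{k}} -\log \lVert \hat{x} \rVert_{v} -\frac{\log \lvert \res F \rvert_{v}}{2 d (d -1)} \, \text{.} \]
The function $u_{v}$ is H\"{o}lder continuous for $\delta_{v}$, and it vanishes when $v \notin S_{f}$. Let $X$ be a finite $\Gal(\Qb/K)$-stable set of periodic points and let $c \in \PP(K) \setminus X$. The product formula gives
\begin{equation}
\label{equation:product}
\sum_{v} n_{v} \sum_{\substack{x, y \in X\\ x \neq y}} G_{v}(x, y) = 0 \quad \text{and} \quad \sum_{v} n_{v} \sum_{x \in X} G_{v}(x, c) = \lvert X \rvert \, \hat{h}_{f}(c) \, \text{.}
\end{equation}
Here $\hat{h}_{f}(c)$ is the canonical height of $c$, which is positive if $c$ has infinite orbit.

When $v$ is finite, $u_{v}$ extends continuously to the Berkovich line and $\delta_{v}$ extends to the spherical kernel. For every $v$, the bilinear form
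\[ (\nu, \nu')_{v} = \iint G_{v} \, d\nu \, d\nu' \]
is positive semidefinite on the real span of the probability measures with continuous potentials. Indeed, the equilibrium measure $\mu_{v}$ of $f$ satisfies $\int G_{v}(x, \cdot) \, d\mu_{v} = 0$ for all $x$, and measures of total mass $0$ in this span have nonnegative energy (see~\cite[Sections~2 and~4]{FRL2006}).

Fix a finite set of places $S \supset S_{f}$ and a common H\"{o}lder exponent $\alpha \in (0, 1]$ for the functions $u_{v}$ with $v \in S$. In the rest of this section, $C$ denotes positive constants that depend only on $K$, $F$ and $S$.

Let $v \in S$, $x \in \PP(\C_{v})$ and $0 < \eta < 1$. If $v$ is finite, let $\nu_{x, \eta}$ be the Dirac mass at the Berkovich point given by the closed ball with center $x$ and radius $\eta$. If $v$ is archimedean, let $\nu_{x, \eta}$ be the image of the uniform probability measure on $\lbrace \lvert z \rvert = \eta \rbrace$ under a rotation of the sphere that sends $0$ to $x$.

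\begin{lemma}
\label{lemma:regular}
For all $v \in S$ and $x, y \in \PP(\C_{v})$, writing $\delta = \delta_{v}(x, y)$, we have
\[ -\log(\delta +2 \eta) -C \eta^{\alpha} \leq (\nu_{x, \eta}, \nu_{y, \eta})_{v} -u_{v}(x) -u_{v}(y) \leq -\log \max\lbrace \delta, \eta \rbrace +C \eta^{\alpha} \, \text{.} \]
\end{lemma}

\begin{proof}
The measure $\nu_{x, \eta}$ is supported in the closure of the ball with center $x$ and radius $\eta$. Hence $\int u_{v} \, d\nu_{x, \eta}$ differs from $u_{v}(x)$ by at most $C \eta^{\alpha}$. It remains to estimate $I = \iint \log \delta_{v} \, d\nu_{x, \eta} \, d\nu_{y, \eta}$. If $v$ is finite, then $I = \log \max\lbrace \delta, \eta \rbrace$. If $v$ is archimedean, then $I \leq \log(\delta +2 \eta)$ by the triangle inequality. Moreover, Jensen's formula gives
\[ \int \log \delta_{v}(\cdot, z) \, d\nu_{0, \eta} = \log \frac{\max\lbrace \lvert z \rvert, \eta \rbrace}{\sqrt{1 +\lvert z \rvert^{2}} \sqrt{1 +\eta^{2}}} \geq \log \max\lbrace \delta_{v}(0, z), \eta \rbrace -\eta^{2} \, \text{.} \]
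Applying this in each variable, we obtain $I \geq \log \max\lbrace \delta, \eta \rbrace -2 \eta^{2}$.
\end{proof}

The next estimate is the one behind the quantitative equidistribution theorem of~\cite{FRL2006}, except that we keep the contribution of the close pairs. We write $\nu_{X, \eta} = \sum_{x \in X} \nu_{x, \eta}$.

\begin{lemma}
\label{lemma:energy}
Let $X$ be a $\Gal(\Qb/K)$-stable set of $N \geq 2$ periodic points, and let $0 < \eta \leq N^{-1/\alpha}$. Then, for every $v \in S$, we have
\[ (\nu_{X, \eta}, \nu_{X, \eta})_{v} +\sum_{\substack{x, y \in X\\ x \neq y}} \log^{+} \frac{\eta}{\delta_{v}(x, y)} \leq C N \log \frac{1}{\eta} \, \text{.} \]
\end{lemma}

\begin{proof}
Denote the left-hand side by $E_{v}$, so that $E_{v} \geq 0$. By Lemma~\ref{lemma:regular}, we have
\[ E_{v} \leq \sum_{x \neq y} G_{v}(x, y) +N \log \frac{1}{\eta} +2 N \sup \lvert u_{v} \rvert +C N^{2} \eta^{\alpha} \, \text{,} \]
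and $N^{2} \eta^{\alpha} \leq N$. Since $G_{v} \geq 0$ for $v \notin S$, the first identity in~\eqref{equation:product} yields $\sum_{v \in S} n_{v} E_{v} \leq C N \log(1/\eta)$.
\end{proof}

\subsection{Periodic points near a critical point}

Assume now that $c \in \PP(K)$ is a critical point of $f$ with infinite orbit. As in the work on Ih's conjecture~\cite{BIR2008,P2008,Y2022}, we want to bound the terms with $v \in S$ in the second identity in~\eqref{equation:product}, and the obstacle is the logarithmic pole of $G_{v}(\cdot, c)$. In~\cite{BIR2008}, it is handled with linear forms in logarithms, and in~\cite{P2008}, by assuming that $c$ lies in the Fatou set at every place. We use instead two dynamical facts. A cycle that comes too close to $c$ attracts it. Also, two periodic points close to $c$ stay close to each other for a long time, which costs energy.

Choose $\Lambda \geq 4$ such that, for all $v \in S$ and $x, y \in \PP(\C_{v})$, we have
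\begin{align*}
\delta_{v}(f(x), f(y)) & \leq \Lambda \, \delta_{v}(x, y) \, \text{,}\\
\delta_{v}(f(x), f(y)) & \leq \Lambda \max\lbrace \delta_{v}(x, c), \delta_{v}(y, c) \rbrace \, \delta_{v}(x, y) \, \text{.}
\end{align*}
This is possible because $f$ is Lipschitz for $\delta_{v}$ and its expansion at $c$ has no linear term.

\begin{lemma}
\label{lemma:capture}
For each $v \in S$, at most one cycle of $f$ contains a point $x$ such that $\delta_{v}(x, c) \leq \Lambda^{-2 n}$, where $n$ is the period of $x$.
\end{lemma}

\begin{proof}
Let $x$ be such a point, and set $\rho = \delta_{v}(x, c)$. If $\delta_{v}(z, x) \leq \rho$, then
\[ \delta_{v}(f^{\circ n}(z), x) \leq 2 \rho \Lambda^{n} \delta_{v}(z, x) \leq \tfrac{1}{2} \delta_{v}(z, x) \, \text{.} \]
Thus, the orbit of $c$ converges to the cycle of $x$, which determines this cycle.
\end{proof}

\begin{lemma}
\label{lemma:main}
Let $X$ be the union of the conjugates over $K$ of a cycle with period $n$, and suppose that $N = \lvert X \rvert \geq 2$. Let $v \in S$ be such that $\delta_{v}(x, c) > \Lambda^{-2 n}$ for all $x \in X$. Then
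\[ \sum_{x \in X} G_{v}(x, c) \leq 2 n \log \Lambda +C (N \log N)^{3/4} \, \text{.} \]
\end{lemma}

\begin{proof}
Set $\eta = N^{-1/\alpha}$. List the points $x_{1}, \dotsc, x_{N}$ of $X$ by increasing distance from $c$, and define
\[ \tau_{j} = \log^{+} \frac{\eta}{2 \delta_{v}(x_{j}, c)} \quad \text{and} \quad H = \sum_{\substack{x, y \in X\\ x \neq y}} \log^{+} \frac{\eta}{\delta_{v}(x, y)} \, \text{.} \]
We have $2 n \log \Lambda \geq \tau_{1} \geq \dotsb \geq \tau_{N}$ by hypothesis, and $H \leq C N \log N$ by Lemma~\ref{lemma:energy}.

The points $x_{1}, \dotsc, x_{j}$ are at mutual distances at most $2 \delta_{v}(x_{j}, c)$. Therefore,
\begin{equation}
\label{equation:cluster}
j (j -1) \tau_{j} \leq H \, \text{.}
\end{equation}
Next, consider the pairs $\bigl( f^{\circ k}(x_{1}), f^{\circ k}(x_{2}) \bigr)$ for the integers $k$ with $0 \leq k < \tau_{2}/(2 \log \Lambda)$. Each consists of two distinct points of $X$, since $f$ permutes $X$. These pairs are distinct, since $k < n$. Each of them contributes at least $\tau_{2} -k \log \Lambda \geq \tau_{2}/2$ to $H$. Therefore,
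\begin{equation}
\label{equation:shadow}
\tau_{2}^{2} \leq 4 H \log \Lambda \, \text{.}
\end{equation}
Let $J = \lceil (N \log N)^{1/4} \rceil$. Using~\eqref{equation:shadow} for $j \leq J$ and~\eqref{equation:cluster} for $j > J$, we obtain
\begin{equation}
\label{equation:tail}
\sum_{j = 1}^{N} \tau_{j} \leq \tau_{1} +J \tau_{2} +\frac{H}{J} \leq 2 n \log \Lambda +C (N \log N)^{3/4} \, \text{.}
\end{equation}

Now set $\varepsilon = \eta/N$. We have
\[ 1 +\frac{2 \varepsilon}{\delta_{v}(x_{j}, c)} \leq \left( 1 +\frac{4}{N} \right) e^{\tau_{j}} \, \text{,} \]
and so the lower bound in Lemma~\ref{lemma:regular} gives
\[ G_{v}(x_{j}, c) \leq (\nu_{x_{j}, \varepsilon}, \nu_{c, \varepsilon})_{v} +\tau_{j} +\frac{C}{N} \, \text{.} \]
Finally, by the Cauchy--Schwarz inequality, Lemma~\ref{lemma:regular} and Lemma~\ref{lemma:energy},
\[ (\nu_{X, \varepsilon}, \nu_{c, \varepsilon})_{v} \leq (\nu_{X, \varepsilon}, \nu_{X, \varepsilon})_{v}^{1/2} \, (\nu_{c, \varepsilon}, \nu_{c, \varepsilon})_{v}^{1/2} \leq C \sqrt{N} \log N \, \text{.} \]
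Summing over $j$ and using~\eqref{equation:tail}, we obtain the desired inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:units}]
A finite extension of $K$ changes the number of conjugates of a cycle by a bounded factor. Hence we may assume that $f$ has a critical point $c \in \PP(K)$ with infinite orbit and that $S \supset S_{f}$. By Lemma~\ref{lemma:capture}, all but finitely many cycles satisfy the hypotheses of Lemma~\ref{lemma:main} at every $v \in S$. It suffices to treat those.

Let $\cC$ be such a cycle, with period $n$ and $r$ conjugates, and suppose that $\lambda(\cC)$ is an $S$-unit. The union $X$ of the conjugates of $\cC$ has $N = r n$ elements. The multipliers of these conjugates are also $S$-units. By~\eqref{equation:critical}, we have $\delta_{v}(x, c) = 1$, and hence $G_{v}(x, c) = 0$, for all $x \in X$ and all $v \notin S$. Dividing the second identity in~\eqref{equation:product} by $N$ and applying Lemma~\ref{lemma:main}, we obtain
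\[ 0 < \hat{h}_{f}(c) \leq \frac{2 \lvert S \rvert \log \Lambda}{r} +C \frac{(\log N)^{3/4}}{N^{1/4}} \, \text{.} \]
Since $N \geq r$, the right-hand side tends to $0$ as $r \rightarrow \infty$, uniformly in $n$. Thus, $r$ is bounded.
\end{proof}

\begin{remark}
If $f$ is postcritically finite, then all its nonzero multipliers are $S_{f}$-units by Proposition~\ref{proposition:good}. Hence the hypothesis of Theorem~\ref{theorem:attracting} cannot be removed, and a different idea is needed for the following problem.
\end{remark}

\begin{question}
\label{question:pcf}
Can a nonexceptional postcritically finite map have infinitely many cycles with multiplier in a given number field?
\end{question}

Among the maps $z \mapsto z^{2} +c$ with $c \in \Q$, this concerns only $c = -1$.

\appendix

\section{Cycles with few conjugates}
\label{section:conjugates}

This appendix is devoted to Proposition~\ref{proposition:conjugates}. A Galois-stable cycle is defined pointwise over an abelian extension of $K$. Thus, the case $D = 1$ follows from the theorem of Ferraguti and Pagano~\cite[Theorem~5.1]{FP2026} on small points in $K^{\mathrm{ab}}$, whose proof also goes through a preperiodic curve in $\PP \times \PP$. We need the base of the abelian extension to vary among all fields of bounded degree, and so we give a complete argument. The alternative between a Frobenius element and an element of inertia in Claim~\ref{claim:congruence} goes back to~\cite{AD2000,ADZ2014}.

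Assume that $f \in K(z)$ is not postcritically finite. Choose five distinct points in the forward orbit of a critical value of $f$, and a place $v \notin S_{f}$ at which their reductions are distinct. We drop $v$ from the notation. Let $p > d$ be the residue characteristic, let $q_{0}$ be the cardinality of the residue field of $K$ and let $k$ be the residue field of $\Qb$. Reduction is denoted by a tilde. We use two known theorems.

The first is Yuan's equidistribution theorem~\cite[Theorem~3.1]{Y2008} at the place $v$, where the canonical measure is the Dirac mass at the Gauss point because $f$ has good reduction~\cite{CL2006}. It has the following consequence.

\begin{theorem}
\label{theorem:yuan}
Let $(z_{j})$ be a sequence of points in $(\PP)^{e}(\Qb)$ whose coordinates are periodic for $f$, with only finitely many terms in each proper Zariski closed subset. Let $P$ be a multihomogeneous polynomial over $\Qb$ whose largest coefficient has absolute value $1$, and let $\theta < 1$. Then the proportion of the conjugates of $z_{j}$ over $K$ at which $\lvert P \rvert \leq \theta$ tends to $0$, where $P$ is evaluated at lifts of norm $1$.
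\end{theorem}

The second is a case of the dynamical Manin--Mumford theorem of Ghioca, Nguyen and Ye~\cite[Theorem~1.1]{GNY2019} (see also~\cite{MSW2023}). It applies because $f$ is not exceptional.

\begin{theorem}
\label{theorem:dmm}
An irreducible curve in $\PP \times \PP$ that dominates both factors and contains infinitely many preperiodic points of $f \times f$ is preperiodic under $f \times f$.
\end{theorem}

Our goal is to contradict the following fact.

\begin{claim}
\label{claim:form}
If $g$ is an iterate of $f$, then there are no $R \in k(z)^{*}$ and $l \geq 1$ such that $R \circ \tilde{g} = (\tilde{g}')^{l} R$.
\end{claim}

\begin{proof}
Otherwise, $\omega = (dz)^{l}/R$ satisfies $\tilde{g}^{*} \omega = \omega$. For $a \in \PP(k)$, set $W(a) = 1 +\frac{1}{l} \ord_{a} \omega$. Then $W = 1$ outside a finite set, and $\sum_{a} (1 -W(a)) = 2$. Since $p > d$, the local degrees of $\tilde{g}$ are prime to $p$, and hence
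\[ W(a) = \deg_{a}(\tilde{g}) \, W(\tilde{g}(a)) \, \text{.} \]
It follows that the finite set $\Sigma = \lbrace a : W(a) \notin [0, 1] \rbrace$ contains its preimage. As $\tilde{g}$ is surjective, it permutes $\Sigma$ and is totally ramified there. The relation above then forces $W = 0$ on $\Sigma$. Thus, $\Sigma$ is empty.

Each of the five chosen points reduces to a critical value $b$ of some iterate of $\tilde{g}$, and so $W(b) \leq 1/2$. This gives $\sum_{a} (1 -W(a)) \geq 5/2$, a contradiction.
\end{proof}

Set $B = D [K : \Q] q_{0}^{D}$ and $\theta = p^{-1/(B p)} < 1$.

\begin{claim}
\label{claim:congruence}
Let $x$ be a point of a cycle $\cC$ that has at most $D$ conjugates over $K$. There exist $q \in \lbrace 1, q_{0}, \dotsc, q_{0}^{D} \rbrace$ and $y \in \cC$, with $y \neq x$ if $q = 1$, such that a proportion at least $1/D$ of the conjugates $(a, b)$ of $(x, y)$ over $K$ satisfy $\delta(b, a^{q}) \leq \theta$.
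\end{claim}

\begin{proof}
Let $L$ be the fixed field of the stabilizer of $\cC$, so that $[L : K] \leq D$, and let $M = L(x)$. Each element of $\Gal(\Qb/L)$ acts on $\cC$ as an iterate of $f$. Hence $M/L$ is a cyclic Galois extension. Let $q_{1} \leq q_{0}^{D}$ be the cardinality of the residue field of $L$. Write the ramification index of $M/L$ at our place as $e p^{t}$, with $p \nmid e$. Since $M/L$ is abelian, $e$ divides $q_{1} -1$ (see~\cite[Chapter~IV]{S1979}). The absolute ramification index of $M$ is thus at most $B p^{t}$. Therefore, the maximal ideal $\mathfrak{m}$ of the valuation ring $\cO_{M}$ consists of elements with absolute value at most $p^{-1/(B p^{t})}$.

If $t = 0$, let $q = q_{1}$ and let $\sigma$ be a Frobenius element of the decomposition group. Then $\lvert \sigma(z) -z^{q} \rvert \leq \theta$ for all $z \in \cO_{M}$.

If $t \geq 1$, let $\tau$ generate the wild inertia group, which has order $p^{t}$, and let $q = 1$ and $\sigma = \tau^{p^{t -1}} \neq 1$. The additive map $\tau -1$ sends $\mathfrak{m}^{i}$ into $\mathfrak{m}^{i +1}$ for all $i \geq 0$. Moreover, $\sigma -1 \equiv (\tau -1)^{p^{t -1}}$ modulo $p \mathbb{Z}[\tau]$. Hence $\sigma(z) -z \in \mathfrak{m}^{p^{t -1}} +p \cO_{M}$, and again $\lvert \sigma(z) -z^{q} \rvert \leq \theta$ for all $z \in \cO_{M}$.

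In both cases, by considering $z$ or $1/z$, we obtain $\delta(\sigma(z), z^{q}) \leq \theta$ for all $z \in \PP(M)$. Set $y = \sigma(x)$. Since $M/L$ is abelian, every conjugate of $(x, y)$ over $L$ has the form $(a, \sigma(a))$. These make up a proportion at least $1/D$ of the conjugates over $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:conjugates}]
Suppose that infinitely many cycles have at most $D$ conjugates. Claim~\ref{claim:congruence} provides pairs $(x_{j}, y_{j})$ with strictly increasing periods and with a common value of $q$.

\emph{Step 1: an invariant curve.} The quantity $\delta(y, x^{q})$ is the absolute value of the polynomial $Y_{0} X_{1}^{q} -Y_{1} X_{0}^{q}$ at lifts of $x$ and $y$ of norm $1$. By Theorem~\ref{theorem:yuan} with $e = 2$, infinitely many of our pairs must lie on a curve. We may take this curve to be defined over $K$, and we keep only these pairs. By Theorem~\ref{theorem:yuan} with $e = 1$, for all $a \in \PP(\Qb)$ and $\rho < 1$, the proportion of the conjugates of $x_{j}$ within distance $\rho$ of $a$ tends to $0$. As $\Qb$ is countable, a diagonal argument allows us to replace each pair with a conjugate in such a way that
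\begin{equation}
\label{equation:gauss}
\delta(y_{j}, x_{j}^{q}) \leq \theta \quad \text{and} \quad \lim_{j \rightarrow \infty} \delta(x_{j}, a) = 1 \quad \text{for all } a \in \PP(\Qb) \, \text{.}
\end{equation}
After extraction, the pairs lie on an irreducible curve $Z$ over $\Qb$. This curve dominates both factors, and it is not the diagonal if $q = 1$. By Theorem~\ref{theorem:dmm}, the forward images of $Z$ eventually run through a cycle of curves. Every periodic point on $Z$ lies on one of these curves, and so $Z$ is one of them. Thus, $(g \times g)(Z) = Z$ for some iterate $g$ of $f$.

Let $\mathbb{F} = \Qb(x, y)$ be the function field of $Z$, and let $\varphi \colon \mathbb{F} \rightarrow \mathbb{F}$ be the $\Qb$-embedding given by $\varphi(x) = g(x)$ and $\varphi(y) = g(y)$.

\emph{Step 2: an invariant absolute value.} Let $V$ be the finite set of absolute values on $\mathbb{F}$ that extend the Gauss norm of $\Qb(x)$. We claim that $\xi = y -x^{q}$ satisfies $\lvert \xi \rvert_{w} < 1$ for some $w \in V$. If not, $\xi$ is nonzero and $1/\xi$ is integral over the valuation ring of the Gauss norm. This gives an identity
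\[ 1 +R_{1}(x) \xi +\dotsb +R_{m}(x) \xi^{m} = 0 \, \text{,} \]
where the $R_{i}$ have Gauss norm at most $1$. By~\eqref{equation:gauss}, we have $\lvert x_{j} -a \rvert \rightarrow \max\lbrace 1, \lvert a \rvert \rbrace$ for all $a \in \Qb$, so that $\lvert R_{i}(x_{j}) \rvert$ tends to the Gauss norm of $R_{i}$. We also have $\delta(y_{j}, \infty) = \delta(x_{j}^{q}, \infty)$ for large $j$, and this tends to $1$. Hence $\limsup \lvert y_{j} -x_{j}^{q} \rvert \leq \theta$. Evaluating the identity at $(x_{j}, y_{j})$ for large $j$ contradicts the ultrametric inequality. Fix $w \in V$ with $\lvert \xi \rvert_{w} < 1$.

Since $g$ has good reduction, composition with $\varphi$ maps $V$ to itself. This map is surjective. Indeed, as $\mathbb{F}$ is finite over $\varphi(\mathbb{F})$, each element of $V$ has the form $\lvert \varphi(\cdot) \rvert_{w'}$ for some absolute value $w'$ on $\mathbb{F}$. The reduction of $g(x)$ at $w'$ is transcendental over $k$. By good reduction, so is that of $x$, which means that $w' \in V$. Thus, $\varphi$ permutes $V$. Replacing $g$ with an iterate, we may assume that $\varphi$ preserves $w$.

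The residue field $\kappa$ of $w$ is a finite extension of $k(\tilde{x})$ in which $\tilde{y} = \tilde{x}^{q}$, and $\varphi$ induces a $k$-embedding $\tilde{\varphi} \colon \kappa \rightarrow \kappa$ such that $\tilde{\varphi}(\tilde{x}) = \tilde{g}(\tilde{x})$.

\emph{Step 3: an invariant differential.} Note that $\tilde{g}' \neq 0$ because $p > d$. If $q = 1$, set $h = y -x \in \mathbb{F}^{*}$. Then
\[ \frac{\varphi(h)}{h} = \frac{g(y) -g(x)}{y -x} \quad \text{reduces to} \quad \tilde{g}'(\tilde{x}) \, \text{.} \]
If $q > 1$, set $h = dy/dx \in \mathbb{F}^{*}$. As the coefficients of $\tilde{g}$ lie in the field with $q_{0}$ elements,
\[ \frac{\varphi(h)}{h} = \frac{g'(y)}{g'(x)} \quad \text{reduces to} \quad \frac{\tilde{g}'(\tilde{x}^{q})}{\tilde{g}'(\tilde{x})} = \tilde{g}'(\tilde{x})^{q -1} \, \text{.} \]
The value group of $\Qb$ is divisible, and hence equal to that of $w$. Multiplying $h$ by a constant, we may therefore assume that $\lvert h \rvert_{w} = 1$. In both cases, we obtain $\tilde{h} \in \kappa^{*}$ and $l \geq 1$ such that
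\[ \tilde{\varphi}(\tilde{h}) = \tilde{g}'(\tilde{x})^{l} \, \tilde{h} \, \text{.} \]

Let $P$ be the minimal polynomial of $\tilde{h}$ over $k(\tilde{x})$, with degree $m$ and constant term $R(\tilde{x}) \neq 0$. By the last equality, the minimal polynomial of $\tilde{\varphi}(\tilde{h})$ over $k(\tilde{x})$ has degree $m$ and constant term $\tilde{g}'(\tilde{x})^{l m} R(\tilde{x})$. On the other hand, $\tilde{\varphi}(\tilde{h})$ is a root of the monic polynomial of degree $m$ obtained by applying $\tilde{\varphi}$ to the coefficients of $P$. These two polynomials coincide, and hence
\[ R \circ \tilde{g} = (\tilde{g}')^{l m} R \, \text{.} \]
This contradicts Claim~\ref{claim:form} and completes the proof.
\end{proof}

\end{document}
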